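\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Beating the State Space: Sublinear Evaluation of Kronecker Programs,\\ Nested Identities, and Sparse Arithmetic Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

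\begin{document}
\maketitle

\begin{abstract}
\noindent
Dudek et al.\ asked for which algebraic identities exhaustive verification is optimal, and gave an answer based on the hardness of detecting arithmetic progressions. That hypothesis has since been refuted, together with the Hyperclique Hypothesis. The refutations speed up sums of products of table entries whose addresses are fixed linear functions of the variables. We prove a more general speed-up, in which table lookups may be interleaved with Fourier transforms or arbitrary Kronecker products. This lets an address depend on earlier lookups. We obtain the following results.
\begin{enumerate}
\item Consider a vector of dimension $N$ produced by a constant number of Kronecker products and multiplications by tables, each table ignoring a constant fraction of the coordinates. Its entries can be summed in time $O(N^{1-\gamma})$, and $N^\gamma$ such vectors can be added up in time $N^{1+o(1)}$, for some $\gamma>0$.
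\item Over a group $\F_p^t$ of order $n$ with arbitrary further operations, every \emph{tame} identity in $k\ge2$ variables can be verified in time $O(n^{k-\eps})$, at any nesting depth. Exhaustive search is likewise suboptimal for every Feistel network with a constant number of rounds.
\item A $k$-term arithmetic progression in an \emph{arbitrary} set of $n$ integers can be found in time $O(n^{2-\eps})$. The earlier bounds are subquadratic in the size of the universe.
\item Every linear pattern over $\F_p^t$ of trellis width $w\ge2$ can be counted in time $O(n^{w-\eps})$, below the table size of the dynamic program. Amplitudes of constant-depth QAOA circuits and of circuits of constant $T$-depth on $n$ qubits take $O((2-\eps)^n)$ arithmetic operations.
\end{enumerate}
\end{abstract}

\section{Introduction}

An identity in $k$ variables can be checked on a structure with $n$ elements by trying all $n^k$ assignments. Rajagopalan and Schulman~\cite{RS00} showed that this is wasteful for associativity and the other read-once identities. Dudek, Fischer, Gokaj, Jin, K\"unnemann, Mao and Redzic~\cite{DFG26} did the same for distributivity, and asked where such improvements end. They located the boundary with the help of the \emph{$k$-AP Hypothesis}, which says that for $k\ge4$, finding a $k$-term arithmetic progression ($k$-AP) in a subset of $\{1,\dots,U\}$ takes time $U^{2-o(1)}$.

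This boundary did not hold. Alman and Vassilevska Williams~\cite{AV26} refuted the 3SUM and APSP Hypotheses, and three papers~\cite{ALPPW26,CIMY26,Fis26} gave faster algorithms for hypercliques. By a reduction of~\cite{DFG26}, the $k$-AP Hypothesis is false for every $k$~\cite[Theorem~5]{ALPPW26}.

The hyperclique algorithms evaluate sums $\sum_x T_1(L_1x)\cdots T_m(L_mx)$, where the $T_i$ are input tables and the $L_i$ are fixed projections. Two features of more general computations are missing from such sums. The first is \emph{nesting}: in an identity, the result of one lookup determines the address of the next. The second is \emph{intermediate transforms}: many algorithms already avoid enumeration, by alternating table multiplications with Fourier transforms on a vector of states. Their running time is the dimension of that vector. In both cases the steps no longer commute. This leads to our question:

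\begin{center}
\emph{If a computation runs through a large state space but reads only small tables,\\ must it take time proportional to the number of states?}
\end{center}

\subsection{Our Results}

Throughout, programs, identities, patterns and the prime $p$ are fixed, and the savings in the exponent depend on them.

\subsubsection{Sublinear Evaluation of Kronecker Programs}

Let $\Sigma=\Gamma\times Y$ be a finite alphabet with $|Y|\ge2$, and consider vectors indexed by $\Sigma^t=\Gamma^t\times Y^t$. Their dimension is $N=|\Sigma|^t$. A \emph{layer} is a Kronecker product of $t$ arbitrary, possibly different, $\Sigma\times\Sigma$ matrices. A \emph{table} is a diagonal matrix whose entries depend, in an arbitrary way, on the $\Gamma^t$-part of the index only. A \emph{Kronecker program} with $m$ rounds consists of layers $Z_1,\dots,Z_m$ and tables $T_1,\dots,T_m$. Its \emph{output} is the vector
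\[
T_mZ_m\cdots T_2Z_2\,T_1Z_1\one ,
\]
where $\one$ is the all-ones vector. Since layers can permute the alphabet, different tables can in effect ignore different parts of the index. Yates' algorithm computes the output in time $O(N\log N)$.

\begin{theorem}[Main Theorem]\label{thm:main}
For all $\Sigma$ and $m$ there is $\gamma>0$ such that the following holds for $m$-round Kronecker programs over any field of characteristic zero.
\begin{enumerate}[label=(\alph*)]
\item For every $\eps>0$, the sum of the outputs of up to $N^\gamma$ given programs can be computed with $O(N^{1+\eps})$ operations.
\item The sum of the entries of the output of one given program can be computed with $O(N^{1-\gamma})$ operations.
\end{enumerate}
Both algorithms are deterministic.
\end{theorem}

Part (a) is optimal up to the factor $N^\eps$, as the result has $N$ entries. Part (b) takes polynomially less time than writing down any one intermediate vector. When the layers only rearrange coordinates, part (b) is the hyperclique theorem of~\cite{ALPPW26,Fis26}, and part (a) concerns rectangular $k$-wise matrix products, which are studied in~\cite{Rect26}. We claim no novelty for these special cases. Our contribution is the case of arbitrary layers, and the proof does not use the hyperclique algorithms.

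\subsubsection{Nested Identities and Feistel Networks}

Fourier layers turn a data-dependent shift into a table. This gives access to nested lookups. Let $G=\F_p^t$ and $n=|G|$. Consider terms in $k\ge2$ variables built from the addition of $G$ and from operation symbols of arity less than $k$. The operations are arbitrary, and their tables form the input.

Call a $k$-tuple of terms \emph{tame} if it arises from the tuple of variables by invertible $\F_p$-linear changes and by steps that add to one entry an operation applied to other entries. Call an identity \emph{tame} if both sides are linear combinations of entries of tame tuples. Different summands may come from different tuples. For example, let $\odot$ be a binary operation and set
\[
u_1=a,\qquad u_2=b,\qquad u_3=c,\qquad u_{i+3}=u_i+(u_{i+1}\odot u_{i+2}).
\]
The identity $u_{r+1}=u_1$ says that this recurrence has period dividing $r$ for all initial values. It is tame, and its nesting depth grows with $r$.

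\begin{theorem}[Tame Identities]\label{thm:tame}
For every tame identity in $k\ge2$ variables there is $\eps>0$ such that the identity can be verified in randomized time $O(n^{k-\eps})$.
\end{theorem}

This follows from a general search algorithm (Theorem~\ref{thm:search}). The same algorithm finds a fixed point of a Feistel network on $G^k$ in time $O(n^{k-\eps})$, for any constant number of rounds and arbitrary round functions.

\subsubsection{Arithmetic Progressions in Arbitrary Sets}

The refutation of the $k$-AP Hypothesis gives time $O(U^{2-\eps})$ for subsets of $\{1,\dots,U\}$. For $n$ numbers from a universe of size $n^2$, say, this is slower than trying all pairs. See~\cite{Coll26} for a comparison of the sparse and the dense problem. To our knowledge, the following is the first truly subquadratic algorithm for the sparse problem with $k\ge4$.

\begin{theorem}[Sparse $k$-AP Detection]\label{thm:ap}
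For every $k$ there is $\eps>0$ such that one can decide in randomized time $O(n^{2-\eps})$ whether a set of $n$ integers of polylogarithmic bit length contains a nontrivial $k$-AP.
\end{theorem}

\subsubsection{Further Results on Linear Patterns and Quantum Circuits}

Let $L_1,\dots,L_m$ be nonzero linear forms in $r$ variables over $\F_p$. The \emph{width} of this sequence is
\[
\max_j\ \dim\bigl(\Span(L_1,\dots,L_j)\cap\Span(L_{j+1},\dots,L_m)\bigr).
\]
Its minimum over all orderings is known as trellis width or matroid pathwidth~\cite{Kas08}. Dynamic programming with FFTs counts the occurrences of a pattern of width $w$ in time $\tilde O(n^w)$, regardless of $r$. For $w=1$ this is almost linear in the input size. For every larger $w$ it can be improved.

\begin{theorem}[Linear Patterns]\label{thm:trellis}
For every sequence $L_1,\dots,L_m$ of width at most $w$, where $w\ge2$, there is $\eps>0$ such that the following holds. Given $f_1,\dots,f_m\colon G\to\Z$ with values of polylogarithmic bit length, one can compute $\sum_{x\in G^r}\prod_jf_j(L_j(x))$ in deterministic time $O(n^{w-\eps})$.
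\end{theorem}

For instance, the sequence $x_1,\ x_2-x_1,\ x_2,\ \dots,\ x_r-x_{r-1},\ x_r,\ x_1-x_r$ has width at most $2$. Hence $\tr(D_1C_1\cdots D_rC_r)$ can be computed in time $O(n^{2-\eps})$ for diagonal $D_i$ and $G$-circulant $C_i$. In particular, the closed walks of any fixed length in an induced subgraph of a Cayley graph of $G$ can be counted in this time, although the graph may have $\Theta(n^2)$ edges.

\begin{corollary}[Quantum Circuits]\label{cor:quantum}
For all $d$ and $h$ there is $\eps>0$ such that the following holds. Let $C$ be an $n$-qubit circuit with $d$ stages. Each stage is either a tensor product of one-qubit gates, or a product of polynomially many diagonal gates on at most $h$ qubits each. Then $\langle0^n|C|0^n\rangle$ can be computed exactly with $O((2-\eps)^n)$ arithmetic operations.
\end{corollary}

This covers QAOA~\cite{FGG14} of any constant depth on dense instances. It also covers Clifford$+T$ circuits of constant $T$-depth, because every Clifford operation can be written with a constant number of such stages and no ancillas~\cite{BMN22}.

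\paragraph{Earlier Ideas That We Use.}
Our splitting of a layer into a local part and a low-rank part is a form of the non-rigidity of Kronecker products. The interpolation argument is due to Alman and Williams~\cite{AW17}, and general Kronecker products were treated by Alman~\cite{Alm21} and Kivva~\cite{Kiv21}. The strategy of splitting a computation into a low-rank term and a term of simpler shape comes from the refutations of the Exponential Time Hypothesis~\cite{Ant26,OAI26} and the Hyperclique Hypothesis~\cite{ALPPW26}. Hashing labels modulo a small prime and listing the survivors is familiar from reductions for Exact Triangle~\cite{VX20,AV26,Rect26}. The digit decomposition in Section~\ref{sec:ap} adapts the reduction from $k$-AP to hyperclique in~\cite{DFG26}.

\subsection{Conclusion and Open Problems}

For Kronecker programs with a constant number of rounds, the answer to our question is no. We do not settle the question of~\cite{DFG26} for arbitrary Cayley tables: it remains open whether \emph{every} identity in three variables can be verified in truly subcubic time. Theorem~\ref{thm:tame} needs the addition of $G$, and it needs the lookups to be computable in place. We also do not know whether Theorems~\ref{thm:tame} and~\ref{thm:trellis} hold over cyclic groups. Finally, our savings are tiny and decay rapidly with the number of rounds. We have not tried to optimize them.

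\section{Preliminaries}

We write $[t]=\{1,\dots,t\}$ and $q=|\Sigma|$, and $\tilde O$ hides polylogarithmic factors. Randomized algorithms succeed with high probability. Let $\K$ be a field of characteristic zero. In Section~\ref{sec:main} we count arithmetic operations in $\K$ together with word-RAM steps for bookkeeping. Remark~\ref{rem:bits} deals with bit complexity.

\paragraph{Programs.}
We allow programs on any finite set $P$ of \emph{positions}, with outputs in $\K^{\Sigma^P}$. A layer is given by its $|P|$ factors, and a table by its $|\Gamma|^{|P|}$ values. A product of layers is a layer and a product of tables is a table. Identity matrices are both. Hence any product of a constant number of layers and tables, applied to $\one$, is the output of a program with a constant number of rounds.

For $I\subseteq P$ and $u\in\Sigma^I$, let $e_u\in\K^{\Sigma^I}$ be the unit vector. We write $v(u,\cdot)$ and $T(u,\cdot)$ for the vector and the table on $P\setminus I$ obtained by fixing the letters in $I$ to $u$. For $\ell\in\K^{\Sigma^I}$, the \emph{contraction} of $v$ with $\ell$ is
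\[
\ell[v]=\sum_{u\in\Sigma^I}\ell(u)\,v(u,\cdot)\in\K^{\Sigma^{P\setminus I}}.
\]
A \emph{local operator} on $I$ is a matrix $e_ue_{u'}^\top\otimes\Id$ with $u,u'\in\Sigma^I$.

\paragraph{Rectangular Matrix Multiplication.}
The next lemma says that a matrix product costs essentially its output size, provided that the inner dimension is polynomially smaller than the number of rows and there are enough columns. It follows from the construction of Coppersmith and Winograd~\cite{CW90,Cop97}, and we include the calculation in Appendix~\ref{app:mm}. Much better rectangular bounds are now available; see~\cite{ABZ26}.

\begin{lemma}\label{lem:mm}
For every $c\in(0,1)$ there is $\kappa\ge1$ such that, for every $\eps>0$, a $W\times W^{1-c}$ matrix and a $W^{1-c}\times W^\kappa$ matrix can be multiplied with $O(W^{1+\kappa+\eps})$ operations. The algorithm is the recursion of a fixed bilinear identity with rational coefficients.
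\end{lemma}

\section{Sublinear Complexity of Kronecker Programs}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. Part (b) follows from part (a), which we prove by induction on the number of rounds.

Write an output as $TZv$, where $v$ is the output of a shorter program, and split $Z$ into a short sum of local operators and a part of low rank. A local operator almost commutes with $T$. So in the first part, $T$ merges with the previous table, and we are left with more programs but fewer rounds.

For the second part, a rank bound alone does not help, since we cannot afford to compute $v$. We arrange that the rank drops within a small block of positions. Then only a few contractions of $v$ along this block are needed. Each is a short sum of shorter programs, so the induction hypothesis computes it at the cost of its own size. The last tables of all programs are then applied together by rectangular matrix multiplication. The $Y$-coordinates, which the tables ignore, supply the many columns that Lemma~\ref{lem:mm} requires.

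\subsection{Slicing, Splitting and Accumulating}

\begin{lemma}[Slicing Lemma]\label{lem:slice}
Let $v$ be the output of an $m$-round program on $P$, let $I\subseteq P$ and let $\ell\in\K^{\Sigma^I}$. Then $\ell[v]$ is the sum of the outputs of $q^{m|I|}$ programs with $m$ rounds on $P\setminus I$. These can be written down in time equal to their total size, up to a factor polynomial in $|P|$.
\end{lemma}

\begin{proof}
Write $Z_j=Z_j^I\otimes Z_j'$, with $Z_j'$ a layer on $P\setminus I$, and $T_j=\sum_{u\in\Sigma^I}e_ue_u^\top\otimes T_j(u,\cdot)$. Expanding gives
\[
\ell[v]=\sum_{u_1,\dots,u_m\in\Sigma^I}\Bigl(\ell(u_m)\,(Z_1^I\one)(u_1)\prod_{j=2}^mZ_j^I(u_j,u_{j-1})\Bigr)\,T_m(u_m,\cdot)Z_m'\cdots T_1(u_1,\cdot)Z_1'\one .
\]
In each summand, absorb the scalar in parentheses into a table.
\end{proof}

\begin{lemma}[Splitting Lemma]\label{lem:split}
For every $\eta\in(0,1]$ there is $c\in(0,1)$ such that the following holds for all sufficiently large $s$. Every layer $Z$ on $s$ positions can be written as $Z=Z'\Delta$, where $Z'$ is a layer, $\Delta$ is a layer with diagonal factors, and
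\[
Z'=Q+\sum_{\rho=1}^Ra_\rho\ell_\rho^\top,\qquad R\le q^{(1-c)s}.
\]
Here $Q$ is a linear combination of at most $q^{\eta s}$ local operators, each on at most $\eta s$ positions. All these objects can be computed with $O(q^{4s})$ operations. Afterwards $Q$ can be applied to a vector with $O(sq^s)$ operations. The constants depend only on $q$ and $\eta$.
\end{lemma}

\begin{proof}
We first factor a single $q\times q$ matrix $M$. Let $E$ be a projection onto the image of $M$. Add to $M$ a map that sends $\ker M$ isomorphically onto $\ker E$ and vanishes on a complement of $\ker M$. The result $M'$ is invertible, and $M=EM'$. Next, $M'$ is a matrix of determinant one times $\diag(\det M',1,\dots,1)$. By Gaussian elimination, a matrix of determinant one is a product of $O(q^2)$ matrices $A=\Id+\lambda e_ie_j^\top$ with $i\ne j$. If $J$ negates the $i$-th coordinate, then $JAJ=A^{-1}$, so $A=(AJ)J$ is a product of two involutions.

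Apply this to every factor of $Z$ and pad with identity matrices. We obtain
\[
Z=E_r\cdots E_1\Delta ,
\]
where $r$ depends only on $q$, the factors of the layer $E_r$ are projections, and the factors of the other layers $E_j$ are involutions. Put $Z'=E_r\cdots E_1$.

Fix $j$, and let $\lambda=0$ if $j=r$ and $\lambda=-1$ otherwise. The $i$-th factor of $E_j$ equals $\Id+(\lambda-1)\Pi_i$ for a projection $\Pi_i$. Diagonalizing the $\Pi_i$ gives an invertible layer $V$ and functions $w_i\colon\Sigma\to\{0,1\}$ with
\[
E_j=V\diag\bigl(\lambda^{w(x)}\bigr)_{x\in\Sigma^s}V^{-1},\qquad w(x)=\sum_iw_i(x_i),
\]
where $0^0=1$. Let $\mu$ be the mean of $w$ over $\Sigma^s$, and let $\theta>0$ be a small constant. Let $g$ be the polynomial of least degree with $g(z)=\lambda^z$ for all integers $z\ge0$ with $|z-\mu|\le\theta s$. Its degree is at most $2\theta s$. Define
\[
Q_j=V\diag\bigl(g(w(x))\bigr)_xV^{-1}.
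\]
By Hoeffding's inequality, at most $2e^{-2\theta^2s}q^s$ strings $x$ satisfy $|w(x)-\mu|>\theta s$. The matrix $E_j-Q_j$ is an explicit sum of rank-one matrices, one for each such string.

Since $g$ interpolates integer values at consecutive integers, $g(z)=\sum_{d\le2\theta s}g_d\binom zd$ with integers $g_d$. Moreover $\binom{w(x)}d=\sum_{|I|=d}\prod_{i\in I}w_i(x_i)$. Therefore
\[
Q_j=\sum_{|I|\le2\theta s}g_{|I|}\Bigl(\bigotimes_{i\in I}\Pi_i\Bigr)\otimes\Id .
\]
This sum has at most $2^{H(2\theta)s}$ terms, where $H$ is the binary entropy function.

Now let $Q=Q_r\cdots Q_1$. Multiplying out gives at most $2^{rH(2\theta)s}$ terms, each acting on at most $2r\theta s$ positions. Each term is a linear combination of at most $q^{4r\theta s}$ local operators. Choose $\theta$ so small that $2r\theta\le\eta$ and $2^{rH(2\theta)}q^{4r\theta}\le q^\eta$. Then $Q$ has the required form. The remainder
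\[
Z'-Q=\sum_{j=1}^rE_r\cdots E_{j+1}(E_j-Q_j)Q_{j-1}\cdots Q_1
\]
is an explicit sum of at most $2re^{-2\theta^2s}q^s$ rank-one matrices. For $c=\theta^2/\ln q$ and large $s$, this number is at most $q^{(1-c)s}$. The construction uses a constant number of products of $q^s\times q^s$ matrices and the expansion above. Finally, $Q$ is a product of $3r$ layers and diagonal matrices, so Yates' algorithm applies it with $O(sq^s)$ operations.
\end{proof}

\begin{lemma}[Accumulation Lemma]\label{lem:acc}
Let $c$ and $\kappa$ be as in Lemma~\ref{lem:mm}. Let $I\subseteq[t]$ and $W=q^{|I|}$, and suppose that $|Y|^{t-|I|}\ge W^\kappa$. Suppose we are given $R\le W^{1-c}$ tables $T_\rho$ on $[t]$ and vectors $a_\rho\in\K^{\Sigma^I}$ and $b_\rho\in\K^{\Sigma^{[t]\setminus I}}$. Then for every $\eps>0$ we can compute $\sum_{\rho=1}^RT_\rho(a_\rho\otimes b_\rho)$ with $O(N^{1+\eps})$ operations.
\end{lemma}

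\begin{proof}
Write an index as $(u,g,y)$ with $u\in\Sigma^I$, $g\in\Gamma^{[t]\setminus I}$ and $y\in Y^{[t]\setminus I}$. Tables do not depend on $y$, so the entry to be computed is
\[
\sum_{\rho=1}^R\bigl(T_\rho(u,g)\,a_\rho(u)\bigr)\cdot b_\rho(g,y).
\]
For fixed $g$, this is the product of a $W\times R$ matrix and an $R\times|Y|^{t-|I|}$ matrix. Cut the columns into groups of $W^\kappa$ and apply Lemma~\ref{lem:mm}. This costs $O(W^{1+\eps}|Y|^{t-|I|})$ operations, which also covers forming the first matrix. Summing over $g$ gives $O(NW^\eps)$.
\end{proof}

\subsection{The Induction}

Local operators fix the letters at a few positions, so we prove a slightly stronger statement. A program \emph{pinned} on $S\subseteq[t]$ consists of a string $\alpha\in\Sigma^S$ and a program on $[t]\setminus S$. If the latter has output $v$, then the pinned program has output $e_\alpha\otimes v$. Put
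\[
\gamma_0=\min\{1/2,\ \log|Y|/\log q\}.
\]
Then $N^{\gamma_0}$ programs with a constant number of rounds have total size $O(N)$.

\begin{proposition}\label{prop:ind}
For every $m\ge1$ there is $\gamma_m\in(0,\gamma_0]$ with the following property. Given $D\le N^{\gamma_m}$ programs with $m$ rounds, each pinned on its own set of at most $\gamma_mt$ positions, the sum of their outputs can be computed with $O(N^{1+\eps})$ operations, for every $\eps>0$.
\end{proposition}

\begin{proof}
We may assume that $t$ is large. Factors polynomial in $t$ are absorbed into $N^\eps$. We regard a table on $[t]\setminus S$ as a table on $[t]$ that ignores $S$.

For $m=1$, each output is a table applied to a Kronecker product of $t$ vectors. Let $\kappa$ belong to $c=1/2$ in Lemma~\ref{lem:mm}. Choose a constant $B$ so large that a set $I$ of $\lfloor t/B\rfloor$ positions satisfies the hypothesis of Lemma~\ref{lem:acc}. That lemma proves the claim with $\gamma_1=\min\{\gamma_0,1/(4B)\}$.

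\paragraph{Parameters.}
Let $m\ge2$ and $\gamma'=\gamma_{m-1}$. Put $\eta=\gamma'/(2m)$. Let $c$ be the constant of Lemma~\ref{lem:split} for $\eta$, and let $\kappa$ be the constant of Lemma~\ref{lem:mm} for $c/2$. Partition $[t]$ into $B$ blocks $I_1,\dots,I_B$ whose sizes differ by at most one, and put $W_j=q^{|I_j|}=\Theta(N^{1/B})$. Choose the constant $B\ge9$ so large that, for all $j$,
\begin{equation}\label{eq:blocks}
|Y|^{t-|I_j|}\ge W_j^\kappa\qquad\text{and}\qquad W_j^m\le N^{\gamma'/2}.
\end{equation}
Finally, set $\gamma_m=\min\{\gamma'/2,\ c/(4B)\}$. None of these constants depends on $\eps$. For every $j$ and every pinned set $S$ we have
\begin{equation}\label{eq:small}
D\le W_j^{c/2},\qquad|S|\le|I_j|/2,\qquad|S\cup I_j|\le t/2.
\end{equation}

\paragraph{Splitting the Last Layer.}
Consider one of the given programs, with output $e_\alpha\otimes TZv$. Here $v$ is the output of an $(m-1)$-round program on $[t]\setminus S$. Apply Lemma~\ref{lem:split} to the part of $Z$ on each set $I_j\setminus S$. By~\eqref{eq:small} these sets are large. Over all programs, this costs $O(DN^{4/B})=O(N)$ operations.

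The diagonal layers $\Delta$ commute with the last table of $v$, so we absorb them into the last layer of $v$. We may therefore assume that $Z=Z^{(1)}\otimes\dots\otimes Z^{(B)}$, where $Z^{(j)}$ is a layer on $I_j\setminus S$ and
\[
Z^{(j)}=Q^{(j)}+\sum_{\rho=1}^{R_j}a_{j\rho}\ell_{j\rho}^\top,\qquad R_j\le W_j^{1-c}.
\]
Put $Q=Q^{(1)}\otimes\dots\otimes Q^{(B)}$ and
\[
X_j=Q^{(1)}\otimes\dots\otimes Q^{(j-1)}\otimes Z^{(j+1)}\otimes\dots\otimes Z^{(B)}.
\]
The matrix $X_j$ acts on the positions outside $S\cup I_j$. Telescoping $Z-Q$ over the blocks gives
\begin{equation}\label{eq:tele}
TZv=TQv+\sum_{j=1}^B\sum_{\rho=1}^{R_j}T\bigl(a_{j\rho}\otimes X_j\,\ell_{j\rho}[v]\bigr).
\end{equation}
We sum the two parts of~\eqref{eq:tele} separately over all $D$ programs.

\paragraph{The Local Part.}
The matrix $Q$ is a linear combination of at most $N^\eta$ local operators $e_ue_{u'}^\top\otimes\Id$, each on a set $J\subseteq[t]\setminus S$ with $|J|\le\eta t$. For such an operator,
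\[
T(e_ue_{u'}^\top\otimes\Id)\,v=e_u\otimes T(u,\cdot)\,e_{u'}[v].
\]
By Lemma~\ref{lem:slice}, $e_{u'}[v]$ is a sum of at most $N^{(m-1)\eta}$ outputs of $(m-1)$-round programs. We multiply $T(u,\cdot)$ and the coefficient of the local operator into their last tables, which adds no round.

Thus the sum of the vectors $e_\alpha\otimes TQv$ over all given programs is a sum of at most $DN^{m\eta}\le N^{\gamma'}$ outputs of pinned programs with $m-1$ rounds. Each is pinned on at most $(\gamma_m+\eta)t\le\gamma't$ positions. These programs have total size $O(N)$. We write them down and add their outputs by one application of the induction hypothesis.

\paragraph{The Low-Rank Part.}
Fix $j$ and write $W=W_j$. By~\eqref{eq:small}, there are at most $DW^{1-c}\le W^{1-c/2}$ pairs of a program and an index $\rho$. Consider one such pair, and let $N'=q^{t-|S\cup I_j|}$. Then $\sqrt N\le N'\le N/W$.

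By Lemma~\ref{lem:slice} and~\eqref{eq:blocks}, the vector $\ell_{j\rho}[v]$ of dimension $N'$ is a sum of at most
\[
W^{m-1}\le N^{\gamma'/2}\le(N')^{\gamma'}
\]
outputs of $(m-1)$-round programs. By the induction hypothesis we compute it with $O((N/W)^{1+\eps})$ operations. We then apply $X_j$ block by block, with $O(tN/W)$ operations. Since there are fewer than $W$ pairs, the total cost is $O(N^{1+\eps})$.

Now put back the pinned letters. Tensor $a_{j\rho}$ with the part of $e_\alpha$ inside $I_j$, and tensor $X_j\ell_{j\rho}[v]$ with the part outside $I_j$. Each pair then contributes a vector $T(a\otimes b)$ with explicitly known $a\in\K^{\Sigma^{I_j}}$ and $b\in\K^{\Sigma^{[t]\setminus I_j}}$. By~\eqref{eq:blocks}, Lemma~\ref{lem:acc} applies with parameter $c/2$. It adds these at most $W^{1-c/2}$ vectors with $O(N^{1+\eps})$ operations. There are only $B$ values of $j$, so the proof is complete.
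\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta=\gamma_m/(2m)$ and $\gamma=\delta/2$. Part (a) is Proposition~\ref{prop:ind} with no pinned positions.

For part (b), let $v$ be the output. Take a set $I$ of $\lfloor\delta t\rfloor$ positions, and let $\ell$ be the all-ones vector on $\Sigma^I$. The vector $\ell[v]$ has the same entry sum as $v$. Its dimension $N'$ satisfies $\sqrt N\le N'=O(N^{1-\delta})$. By Lemma~\ref{lem:slice}, it is a sum of at most $N^{m\delta}\le(N')^{\gamma_m}$ outputs of $m$-round programs. Proposition~\ref{prop:ind} with $\eps=\delta/2$ computes it with $O(N^{1-\delta/2})$ operations, and we add up its entries.
\end{proof}

\begin{remark}[Bit Complexity]\label{rem:bits}
In our applications to discrete problems, $\K=\mathbb Q(\zeta)$ for a primitive $p$-th root of unity $\zeta$. The factors of all layers come from a fixed finite set, the tables have values in $\Z[\zeta]$, and the results are integers of $t^{O(1)}$ bits. Then only finitely many $q\times q$ matrices occur in the whole recursion, and we fix their factorizations and diagonalizations in advance. The coefficients $g_d$ are integers, and Lemma~\ref{lem:mm} uses finitely many rational constants. So the algorithm evaluates a division-free circuit over $\Z[\zeta,1/d]$ for a fixed integer $d$. We evaluate it modulo a sufficiently large power of a prime not dividing $d$. Each operation then takes time $t^{O(1)}$, so the bounds of Theorem~\ref{thm:main} hold on the word RAM after slightly decreasing $\gamma$.
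\end{remark}

\section{Identity Checking Beyond Exhaustive Search}\label{sec:search}

Recall that $G=\F_p^t$ and $n=|G|$. We first describe the searches that we can speed up.

\begin{definition}[Lookup Procedure]
A \emph{lookup procedure} on $k\ge2$ registers $x=(x_1,\dots,x_k)\in G^k$ is a fixed sequence of instructions of three kinds:
\begin{enumerate}[label=(\roman*)]
\item replace $x$ by $Mx$, for a fixed invertible $M\in\F_p^{k\times k}$;
\item replace $x_1$ by $x_1+g(x_2,\dots,x_k)$, where $g\colon G^{k-1}\to G$;
\item record the \emph{label} $h(x_2,\dots,x_k)$, where $h\colon G^{k-1}\to\mathcal R$.
\end{enumerate}
Here $\mathcal R$ is $\Z$ or $\F_p[z]$, and labels have polylogarithmic bit length. Each instruction has its own function $g$ or $h$, and these functions form the input. An initial value $x$ is \emph{accepted} if the recorded labels satisfy a fixed Boolean combination of polynomial equations over $\mathcal R$.
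\end{definition}

\begin{lemma}\label{lem:compile}
For every lookup procedure there are $\Sigma$ and $m$ such that the following holds for even $t$. Let $z_1(x),\dots,z_l(x)$ be the labels recorded on initial value $x$, and let $f_1,\dots,f_l\colon\mathcal R\to\{0,1\}$. Then the vector $\bigl(\prod_if_i(z_i(x))\bigr)_{x\in G^k}$ is the output of an $m$-round Kronecker program of dimension $n^k$, whose tables have size $n^{k-1/2}$.
\end{lemma}

\begin{proof}
Split each register into two halves. Let the $i$-th letter consist of the $i$-th coordinates of all $2k$ halves, so that $\Sigma=\F_p^{2k}$ and there are $t/2$ positions. Let $Y=\F_p$ be the last component of $\Sigma$. A diagonal matrix that is independent of any one half becomes a table after conjugation by a layer that permutes the halves.

To each instruction assign an operator on vectors $v\in\K^{G^k}$. For an instruction that replaces $x$ by $\pi(x)$, take $v\mapsto v\circ\pi$. For the $i$-th recording instruction, take multiplication by $f_i(h(x_2,\dots,x_k))$. If $O_1,\dots,O_r$ are these operators in the order of the instructions, then the desired vector is $O_1\cdots O_r\one$.

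An operator of kind (i) is a layer, and one of kind (iii) is diagonal and independent of $x_1$. An instruction of kind (ii) can be carried out separately on the halves $x_1'$ and $x_1''$ of $x_1$. Consider the shift of $x_1'$ by the corresponding half $g'$ of $g$. The Fourier transform in $x_1'$ is a layer, and it conjugates this shift to multiplication by
\[
\zeta^{\langle\xi,\,g'(x_2,\dots,x_k)\rangle},
\]
where $\xi$ is the frequency. This diagonal matrix is independent of $x_1''$. The other half is symmetric.
\end{proof}

\begin{theorem}[Faster Search]\label{thm:search}
For every lookup procedure on $k$ registers there is $\eps>0$ such that one can find an accepted initial value, or report that there is none, in randomized time $O(n^{k-\eps})$.
\end{theorem}

\begin{proof}
If $t$ is odd, add to $G$ a coordinate that the input functions neither read nor change. So assume that $t$ is even. Let $N=n^k$ and $R=N^\delta$ for a small constant $\delta>0$.

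\emph{Hashing the labels.} Choose a random prime $\mathfrak p$ of $\mathcal R$ whose residue field has $\Theta(R)$ elements. That is, choose a random prime number in $[R,2R]$, or a random monic irreducible polynomial of degree $\lceil\log_pR\rceil$. There are $\Omega(R/\log R)$ choices. Call $x$ a \emph{candidate} if it is accepted when all equations are read modulo $\mathfrak p$.

For fixed $x$, each equation that fails in $\mathcal R$ has a nonzero defect of polylogarithmic bit length, and this defect has polylogarithmically many prime factors. So being a candidate and being accepted disagree for $x$ with probability $\tilde O(1/R)$. In particular, the expected number of candidates that are not accepted is $\tilde O(N/R)$.

Whether $x$ is a candidate depends only on the residues of its $l$ labels. Sum over the $O(R^l)$ accepting tuples of residues, and apply Lemma~\ref{lem:compile} with the $f_i$ being indicators of residue classes. This writes the indicator vector of the candidates as a sum of $O(R^l)$ outputs of $m$-round programs.

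\emph{Counting candidates in cells.} Choose a set $I$ of positions with $q^{|I|}=\Theta(\sqrt R)$. A \emph{cell} is the set of all $x$ with given letters outside $I$. Contracting the indicator vector with the all-ones vector on $\Sigma^I$ gives the number of candidates in every cell. By Lemma~\ref{lem:slice}, this is a sum of $O(R^{l+m/2})$ outputs of programs of dimension $N'=\Theta(N/\sqrt R)$. For small $\delta$, their number is at most $(N')^\gamma$, and building the unsliced tables takes time $\tilde O(R^ln^{k-1/2})\le O(N^{1-\delta})$. Theorem~\ref{thm:main}(a) with $\eps=\delta/4$ then computes all counts in time $O(N^{1-\delta/4})$.

\emph{Scanning.} Go through the cells with a nonzero count, run the procedure exactly on each of their elements, and stop at the first accepted one. Every cell scanned without success contains a candidate that is not accepted. Hence the expected time is $\tilde O((1+N/R)\sqrt R)=\tilde O(N^{1-\delta/2})$. Abort if the time exceeds ten times this bound.

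The algorithm only returns accepted values. If an accepted value exists, then it is a candidate with probability $1-o(1)$, so the algorithm succeeds with probability at least $0.9-o(1)$. We repeat it $O(\log n)$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Identify $G$ with the polynomials of degree less than $t$ in $\mathcal R=\F_p[z]$. Instructions of kind (i) can permute the registers. So every step in the construction of a tame tuple, and also its inverse, can be performed by instructions of kinds (i) and (ii). Since $k\ge2$, any single register can be recorded as a label.

For each summand of the identity, compute its tame tuple in the registers, record the relevant entry, and undo the computation. Accept if the two linear combinations of labels differ. The accepted initial values are exactly the violations of the identity, and Theorem~\ref{thm:search} applies.
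\end{proof}

To find a fixed point of a Feistel network, record all registers, run the rounds, record all registers again, and accept if the two records agree.

\section{Arithmetic Progression Detection in Large Universes}\label{sec:ap}

We prove Theorem~\ref{thm:ap} for all linear patterns with two parameters. Progressions are the case $L_i(x,y)=(2-i)x+(i-1)y$ with all sets equal. The case $k=3$ contains 3SUM, for which the result is due to~\cite{AV26}.

\begin{theorem}
Fix linear forms $L_1,\dots,L_k\colon\Z^2\to\Z$ with $L_1(x,y)=x$ and $L_2(x,y)=y$. There is $\eps>0$ such that the following problem can be solved in randomized time $O(n^{2-\eps})$. Given sets $A_1,\dots,A_k$ of at most $n$ integers of polylogarithmic bit length, decide whether there are $x\ne y$ with $L_i(x,y)\in A_i$ for all $i$.
\end{theorem}

\begin{proof}
Choose a random prime $P\in[n,2n]$. For each $i$ and each residue $u$ modulo $P$, let $\mathrm{rep}_i(u)$ be a uniformly random element of $A_i$ congruent to $u$, if there is one. All choices are independent.

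Suppose that $(x,y)$ is a solution. A nonzero difference of two input numbers has polylogarithmically many prime factors. So for each $i$, the expected number of elements of $A_i$ congruent to $L_i(x,y)$ is polylogarithmic. By Markov's inequality, all $k$ of these numbers are polylogarithmic with probability at least $1/2$. Hence, with probability at least $1/\log^{O(1)}n$,
\begin{equation}\label{eq:rep}
\mathrm{rep}_i\bigl(L_i(x,y)\bmod P\bigr)=L_i(x,y)\qquad\text{for all }i.
\end{equation}

Next we parametrize the pairs of residues so that every form ignores one parameter. Let $b=\lceil P^{1/k}\rceil$. For each $i$, fix a basis $w_i,w_i'$ of the lattice $\Z^2$ with $L_i(w_i)=0$, and define
\[
\sigma(\alpha,\beta)=\sum_{i=1}^kb^{i-1}(\alpha_iw_i+\beta_iw_i')\in\Z^2 .
\]
Write a point of $\{0,\dots,P-1\}^2$ in base $b$, and express its $i$-th pair of digits in the basis $w_i,w_i'$. This shows that the point equals $\sigma(\alpha,\beta)$ for integers $\alpha_i,\beta_i$ of absolute value $O(b)$. We store these $2k$ integers in registers from $\F_2^t$, where $2^t=\Theta(b)$.

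By construction, $L_i(\sigma(\alpha,\beta))$ does not depend on $\alpha_i$. A lookup procedure can therefore record
\[
z_i=\mathrm{rep}_i\bigl(L_i(\sigma(\alpha,\beta))\bmod P\bigr),
\]
together with a bit that says whether $z_i$ exists. It accepts if all $z_i$ exist, $z_1\ne z_2$, and $z_i=L_i(z_1,z_2)$ for all $i$. Every accepted value yields the solution $(z_1,z_2)$. Conversely, if~\eqref{eq:rep} holds, then any $(\alpha,\beta)$ with $\sigma(\alpha,\beta)\equiv(x,y)\pmod P$ is accepted.

The input functions of this procedure can be built in time $\tilde O(n+b^{2k-1})=\tilde O(n^{2-1/k})$. Theorem~\ref{thm:search} runs in time $O(b^{2k-\eps'})=O(n^{2-\eps'/k})$ for some $\eps'>0$. Polylogarithmically many independent repetitions succeed with high probability.
\end{proof}

\section{Linear Patterns and Quantum Circuits}

\begin{proof}[Proof of Theorem~\ref{thm:trellis}]
We show that the usual dynamic program is a Kronecker program of dimension $n^w$. We may assume that the forms span the space of all linear forms, since otherwise the sum only gains a factor that is a power of $n$. Then $x\in G^r$ is the same as a linear map from this space to $G$. Put
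\[
P_j=\Span(L_1,\dots,L_j),\qquad F_j=\Span(L_{j+1},\dots,L_m),\qquad U_j=P_j\cap F_j,\qquad E_j=P_j\cap F_{j-1}.
\]
As $L_j$ lies in both $P_j$ and $F_{j-1}$, the modular law gives
\[
E_j=U_{j-1}+\Span(L_j)=U_j+\Span(L_j).
\]
For $y\in\Hom(U_j,G)$ define
\[
v_j(y)=\sum_{\substack{x\in\Hom(P_j,G)\\ x|_{U_j}=y}}\ \prod_{i\le j}f_i(x(L_i)).
\]
Since $U_0=U_m=0$, we have $v_0=1$, and $v_m$ is the desired number. We also have $P_j=P_{j-1}+E_j$ and $P_{j-1}\cap E_j=U_{j-1}$. So a linear map on $P_j$ is a pair of linear maps on $P_{j-1}$ and $E_j$ that agree on $U_{j-1}$. It follows that
\begin{equation}\label{eq:dp}
v_j(y)=\sum_{\substack{x\in\Hom(E_j,G)\\ x|_{U_j}=y}}f_j(x(L_j))\;v_{j-1}(x|_{U_{j-1}}).
\end{equation}

Take $\Sigma=\F_p^w$, with $Y=\F_p$ the last component, so that $\Sigma^t=G^w$. For a space $U$ of dimension at most $w$, a basis identifies $\Hom(U,G)$ with $G^{\dim U}\times\{0\}\subseteq G^w$, and we extend vectors by zero. Changes of basis are layers. So are the pull-back along a restriction map and the summation over its fibers, because restriction acts separately on the $t$ coordinates of $G$. There are three cases for the step~\eqref{eq:dp}.

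\begin{enumerate}
\item \emph{$\dim E_j\le w$.} Choose a basis of $E_j$ that starts with $L_j$. The step is a pull-back, a multiplication by $f_j$ of the first register, and a summation over fibers. The multiplication is a table because $w\ge2$.
\item \emph{$\dim E_j=w+1$ and $U_{j-1}=U_j$.} Then $x(L_j)$ ranges freely over $G$, and the step is multiplication by the scalar $\sum_af_j(a)$.
\item \emph{$\dim E_j=w+1$ and $U_{j-1}\ne U_j$.} These are two hyperplanes of $E_j$, and neither contains $L_j$. Hence $L_j=u'-u$ with $u\in U_{j-1}\setminus U_j$ and $u'\in U_j\setminus U_{j-1}$. Extend one basis of $U_{j-1}\cap U_j$ by $u$ and by $u'$, respectively, as the first vector. In these bases,
\[
v_j(a',z)=\sum_{a\in G}f_j(a'-a)\,v_{j-1}(a,z).
\]
This convolution is a Fourier layer on the first register, a multiplication by $\widehat{f_j}$ of the first register, and the inverse Fourier layer.
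\end{enumerate}

The initial vector is the unit vector at $0$, which is a layer applied to $\one$. Thus $v_m$ is the entry sum of the output of a Kronecker program with $O(m)$ rounds. Its tables can be built in time $\tilde O(n^{w-1})$, and Theorem~\ref{thm:main}(b) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quantum}]
Add at most $h$ idle qubits, and split the qubits into $h+1$ registers of equal length $t$. Let the $i$-th letter consist of the $i$-th qubits of all registers, so that $\Sigma=\{0,1\}^{h+1}$, and let $Y=\{0,1\}$. A stage of one-qubit gates is a layer.

Every diagonal gate misses some register. Hence a diagonal stage is a product of $h+1$ diagonal matrices, each independent of one register. Each of them is a table up to a permutation of the registers, and can be computed with $2^{ht}n^{O(1)}$ operations.

Finally, $\Pi=|0\cdots0\rangle\langle0\cdots0|$ is a layer, and the amplitude is the entry sum of $\Pi C\Pi\one$. Apply Theorem~\ref{thm:main}(b) over $\mathbb C$.
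\end{proof}

\appendix

\section{Rectangular Matrix Multiplication}\label{app:mm}

Write $\langle a,b,c\rangle$ for the tensor of multiplying an $a\times b$ matrix by a $b\times c$ matrix. The Coppersmith--Winograd tensor
\[
\mathrm{CW}_h=\sum_{i=1}^h(x_0y_iz_i+x_iy_0z_i+x_iy_iz_0)+x_0y_0z_{h+1}+x_0y_{h+1}z_0+x_{h+1}y_0z_0
\]
has border rank $h+2$ over $\mathbb Q$. Label the index sets $\{0\}$, $[h]$ and $\{h+1\}$ by $0$, $1$ and $2$. This divides the tensor into six blocks, one for each triple of labels with sum $2$. We use two standard facts.

\begin{enumerate}
\item \emph{The laser method} (\cite{CW90}; see~\cite[Chapter~15]{BCS97}). Let $\pi$ be a rational distribution on the six blocks, and let $H_x,H_y,H_z$ be the entropies of its marginals. For all $n$ with $n\pi$ integral, $\mathrm{CW}_h^{\otimes n}$ degenerates to a direct sum of $2^{n\min\{H_x,H_y,H_z\}-o(n)}$ copies of the Kronecker product that contains each block $\beta$ exactly $n\pi(\beta)$ times. For this tensor the marginals determine $\pi$.
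\item \emph{The asymptotic sum inequality}~\cite{Sch81,LR83}. If the direct sum of $L$ copies of $\langle a,b,c\rangle$ has border rank at most $r$, then $\langle a^j,b^j,c^j\rangle$ has rank at most $(r/L)^j\,2^{o(j)}$.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:mm}]
By decreasing $c$, we may assume that $\lambda=1/(1-c)>1$ is rational. Let $h\ge2\lambda$ be large, let $\theta=1/(h+2)$, and take
\[
\pi(1,1,0)=\theta,\qquad\pi(0,0,2)=\theta,\qquad\pi(1,0,1)=\lambda\theta,\qquad\pi(0,1,1)=(h-\lambda)\theta .
\]
The $z$-marginal is $(\theta,h\theta,\theta)$. The $x$-marginal and the $y$-marginal each take two values, one of them with probability $(1+\lambda)\theta$. As $h\to\infty$,
\[
H_z=(2+o(1))\,\theta\log_2(1/\theta),\qquad H_x=H_y=(1+\lambda+o(1))\,\theta\log_2(1/\theta).
\]
Since $\lambda>1$, we can fix $h$ such that $H_z$ is the smallest of the three. Note that $2^{H_z}=(h+2)h^{-h\theta}$.

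With the $z$-variables as outputs, the four blocks above are $\langle1,h,1\rangle$, $\langle1,1,1\rangle$, $\langle h,1,1\rangle$ and $\langle1,1,h\rangle$. So a tensor of border rank at most $(h+2)^n$ degenerates to $(h+2)^nh^{-h\theta n}2^{-o(n)}$ copies of
\[
\langle h^{\lambda\theta n},h^{\theta n},h^{(h-\lambda)\theta n}\rangle=\langle W_0,W_0^{1-c},W_0^\kappa\rangle,\qquad W_0=h^{\lambda\theta n},\quad\kappa=(h-\lambda)/\lambda .
\]
The border rank per copy is $h^{h\theta n}2^{o(n)}=W_0^{1+\kappa+o(1)}$. By the asymptotic sum inequality, for every $\eps>0$ there is a power $W_1$ of $W_0$, for large enough $n$, such that $\langle W_1,W_1^{1-c},W_1^\kappa\rangle$ has rank at most $W_1^{1+\kappa+\eps}$ over $\mathbb Q$. All three matrices have at most $W_1^{1+\kappa}$ entries, so applying this identity recursively gives the stated bound.
\end{proof}

\end{document}
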